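\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bounded domains covering a class of negatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

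\begin{abstract}
We show that for every $n\geq 2$ there are bounded domains in $\C^n$, not biholomorphic to the ball, which cover compact K\"ahler manifolds of negative sectional curvature. They can be chosen between two concentric balls whose radii are arbitrarily close to $1$. The examples come from a uniformization theorem: the simply connected cover of the ball, branched to a fixed order along any sufficiently separated family of complex hyperplanes, is biholomorphic to a bounded domain.
\end{abstract}

\subjclass[2020]{32Q05, 32Q30, 32M99, 53C55}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main results}
The function theory of negatively curved K\"ahler manifolds, as proposed by Greene--Wu \cite{GW77}, Siu and Yau, is guided by one question. Is a complete simply connected K\"ahler manifold with negatively pinched sectional curvature biholomorphic to a bounded domain in $\C^n$? We refer to \cite[p.~322]{MS} and \cite{WuYau} for statements of the conjecture. The same program motivates the constructions of Wu--Yang \cite{WY} and Wang \cite{Wang} on total spaces of vector bundles. Here we consider the basic case of universal covers of compact manifolds.

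Let us first recall three groups of results.

(1) If no compact quotient is required, the answer is negative. OpenAI \cite{OA1} constructed a negatively pinched contractible threefold which is not biholomorphic to a bounded domain. See also \cite{OA2} for a one-sided curvature bound.

(2) Compact K\"ahler manifolds of negative sectional curvature which are not ball quotients were found by Mostow--Siu \cite{MS} in dimension $2$, by Deraux \cite{Der} in dimension $3$, and by Stover--Toledo \cite{ST} in every dimension $n\geq2$. The last examples are branched covers of ball quotients, with metrics due to Zheng \cite{Zheng}. Guenancia--Hamenst\"adt \cite{GH} proved that some of them have negatively curved K\"ahler--Einstein metrics. To our knowledge, no manifold of this kind was known to be covered by a bounded domain in $\C^n$.

(3) A bounded domain which covers a compact manifold is the ball if its boundary is $C^2$ (Wong \cite{Wong}, Rosay \cite{Rosay}) or $C^{1,1}$ (Zimmer \cite{Zim}). It is symmetric if it is convex (Frankel \cite{Fra}). The classical nonsymmetric examples are the fiber spaces of Bers and Griffiths \cite{Gri}, such as the universal covers of Kodaira fibrations. These surfaces have metrics of negative bisectional curvature \cite{TY}, but none is known to have a K\"ahler metric of negative sectional curvature.

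In this paper we prove that the ball is not the only bounded domain with a compact negatively curved quotient.

\begin{theorem}\label{main1}
Let $n\geq 2$ and $0<\eta<1$. There is a domain $\Omega\subset\C^n$ such that
\begin{enumerate}[label=(\roman*)]
\item $\{|w|<1-\eta\}\subset\Omega\subset\{|w|<1+\eta\}$;
\item $\Omega$ is the universal cover of a compact K\"ahler manifold with negative sectional curvature;
\item $\Omega$ is not biholomorphic to the ball.
\end{enumerate}
\end{theorem}

Theorem \ref{main1} follows from a uniformization theorem in which no group appears. Give the unit ball $\B\subset\C^n$ its invariant metric $\omega_\B$ of holomorphic sectional curvature $-4$. By a \emph{hyperplane} we mean a nonempty intersection of $\B$ with a complex affine hyperplane. A family $\HH$ of hyperplanes is \emph{$R$-separated} if distinct members are at distance at least $R$. For $d\geq2$, let $Y(\HH,d)\to\B$ be the simply connected cover branched to order $d$ along every member of $\HH$. This is the universal cover of the orbifold $(\B,\HH,d)$. It is a complex manifold, on which the projection is locally biholomorphic or of the form $(y,v)\mapsto(y,v^d)$.

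\begin{theorem}\label{main2}
Let $n\geq2$, $d\geq 2$ and $0<\eta<1$. There is $R=R(n,d,\eta)$ such that for every $R$-separated family $\HH$, the manifold $Y(\HH,d)$ is biholomorphic to a domain $\Omega$ with
\[
\{|w|<1-\eta\}\subset\Omega\subset\{|w|<1+\eta\}.
\]
\end{theorem}

In particular, the uniformization conjecture holds for every Stover--Toledo manifold whose branch divisor has a sufficiently wide collar. We also obtain the following contrast with (3).

\begin{corollary}\label{cor1}
For each $n\geq2$ there are infinitely many pairwise nonbiholomorphic contractible bounded domains in $\C^n$ which cover compact manifolds and have Gromov hyperbolic Kobayashi metric. None of them is biholomorphic to a bounded convex domain, or to a bounded domain with $C^{1,1}$ boundary.
\end{corollary}

\begin{remark}
Near a branch divisor, $Y(\HH,d)$ is modeled on $\{|y|^2+|v|^{2d}<1\}$. This is a disc bundle in a negative line bundle over the ball of dimension $n-1$, which is the setting of the Calabi ansatz in \cite{WY}. Theorem \ref{main1} may also be viewed as a holomorphic counterpart of Kapovich's theorem \cite{Kap} that certain Gromov--Thurston manifolds are quotients of convex projective domains.
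\end{remark}

The proof of Theorem \ref{main2} approximates $Y(\HH,d)$ by covers with finitely many branch divisors. Each of these is continued analytically a short distance beyond the sphere at infinity, which gives a manifold $W_k$. We pass from $W_k$ to $W_{k+1}$ by branching along the next group of hyperplanes and by making the added layer thinner. The main step is a holomorphic embedding $W_{k+1}\to W_k$. It is the flow of a vector field which pushes the new sheets out through the new branch divisors. The errors of this flow are absorbed by the difference between the two layers. Composing the embeddings places every $W_k$ inside the ball $W_0$. We never have to estimate the distortion of the composite map near the boundary.

The idea of changing a domain near a boundary point by a map which is close to the identity elsewhere comes from the technique of exposing points \cite{DFW}. Our vector field is modeled on the chordal Loewner equation. The charts in Section \ref{sec2} are of the type used by Cheng--Yau \cite{CY}, and weighted $L^2$ estimates are used in a standard way to get exponential decay (compare \cite{Delin}).

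\subsection{Further discussions}
Our proof needs $R$ to be large. It does not apply to the examples of Mostow--Siu and Deraux, and it leaves the conjecture open for a general compact manifold of negative curvature.

\begin{question}
Is $Y(\HH,d)$ biholomorphic to a bounded domain whenever $\HH$ is $R$-separated for some $R>0$?
\end{question}

\begin{question}
Can $\Omega$ in Theorem \ref{main1} be chosen so that its Euclidean boundary is homeomorphic to its sphere at infinity? If so, what is the Hausdorff dimension of $\partial\Omega$?
\end{question}

The paper is organized as follows. Section \ref{sec2} contains the local models. In Section \ref{sec3} we construct the manifolds $W_k$, and in Section \ref{sec4} the embeddings between them. Theorem \ref{main2} is proved in Section \ref{sec5}. Section \ref{sec6} treats compact quotients and proves Theorem \ref{main1} and Corollary \ref{cor1}.

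\section{K\"ahler geometry on thickened balls}\label{sec2}

We use \textbf{the following conventions}. The letters $C,c$ denote positive constants which depend only on $n$ and $d$, and $\asymp$ means equality up to such factors. Any further dependence is displayed. We identify a K\"ahler form with its metric.

Write $\B=\{Q>0\}\subset\PP^n$, where $Q$ is a Hermitian form of signature $(1,n)$. A \emph{frame} is a system of linear coordinates $Z=(Z_0,Z',Z_n)$ in which $Q=|Z_0|^2-|Z'|^2-|Z_n|^2$. A frame gives a Euclidean norm $|Z|$ and two systems of affine coordinates,
\[
w=(y,u)=\frac{(Z',Z_n)}{Z_0},\qquad (z,\xi)=\frac{(Z',Z_0)}{Z_0-Z_n}=\frac{(y,1)}{1-u}.
\]
Its \emph{origin} is the point $w=0$. We use the same letter for a hyperplane and its projective closure.

A \emph{gauge} is a smooth function $P>0$ on $\C^{n+1}\setminus\{0\}$ such that $P(\mu Z)=|\mu|^2P(Z)$ for $\mu\in\C^*$ and $\log P$ is plurisubharmonic. Given a gauge and a \emph{thickness} $\eps>0$, we set
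\begin{equation}\label{defs}
\varrho=-\frac{Q}{P},\qquad \varphi=-\log(\eps-\varrho)=\log\frac{P}{Q+\eps P},\qquad \omega=\ddb\varphi
\end{equation}
on $\{\varrho<\eps\}$. The \emph{depth} of a point of $\B$ is $\log(P/Q)=-\log(-\varrho)$.

Fix a regularized maximum $\mathsf M(s,t)$. It is smooth and homogeneous of degree one, it equals $\max(s,t)$ unless $\frac12<\frac st<2$, and $\log\mathsf M(e^s,e^t)$ is convex and nondecreasing in both variables. Put
\[
p_*=\mathsf M\big(|Z_0-Z_n|^2,\tfrac1{100}|Z|^2\big).
\]
Let $\mathcal P$ be the set of gauges $p$ with
\[
\big\|\log(p/|Z|^2)\big\|_{C^6(\PP^n)}\leq\big\|\log(p_*/|Z|^2)\big\|_{C^6(\PP^n)}+1,
\]
where the norms use the Fubini--Study metric of the frame.

Let $\delta=\delta(n,d)>0$ be small. A \emph{model} of \emph{height} $h$ is the domain $\{\varrho<\eps\}$ for a gauge $P=e^hp$, where $p\in\mathcal P$ in some frame and $a:=\eps e^h\leq3\delta$. In the coordinates $w$ it is the domain $\{\sigma>0\}\subset\{|w|<2\}$, where
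\[
\sigma=1-|w|^2+a\,p(1,w)
\]
is uniformly concave on $\{|w|\leq 2\}$. The corresponding \emph{branched model} is its preimage under $(y,v)\mapsto(y,v^d)$. We pull $P,\varrho,\varphi,\omega$ back to it. There $\omega$ degenerates along $\{v=0\}$, but it still defines a length metric.

\begin{lemma}\label{model}
The following hold in every model and every branched model.
\begin{enumerate}
\item We have $\sigma\asymp e^{h-\varphi}$, $|d\varphi|\leq C$ with respect to $\omega$, and
\begin{equation}\label{omega}
\omega\asymp\frac{|dw|^2}{\sigma}+\frac{|\partial\sigma|^2}{\sigma^2}.
\end{equation}
The segment from the origin to $w$ has length at most $C(1+|\varphi(w)-h|)$.
\item If $\omega'$ is defined by a larger admissible thickness, then $\omega'\leq C\omega$. On $\B$ we have $\omega\leq C\omega_\B$. On $\{\varrho\leq-e^{-s}\eps\}$ we have $\omega_\B\leq C(s)\omega$.
\item Let $r_0=r_0(n,d)>0$ be given. There is a bounded function $\theta$, supported within $\omega$-distance $r_0$ of the branch divisor, such that $g=\ddb(\varphi+\theta)$ is K\"ahler and $\omega\leq Cg$. It is a fixed function of $|Z_n|^2/(Q+\eps P)$, and it is zero in an unbranched model.

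Every point is the center of a holomorphic chart, defined on the unit polydisc, whose image lies between the $\omega$-balls of radii $c$ and $r_0$. In this chart $g$ is uniformly Euclidean, and the derivatives of $\varphi$ and $\theta$ of orders $1,\dots,6$ are bounded by $C$. Finally, $|d\varphi|_g\geq c$ on $\{\varrho\geq-\eps\}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{model}]
We have $\varphi=h+\log p-\log\sigma$, so
\[
\omega=\ddb\log p+\frac{\sqrt{-1}\partial\sigma\wedge\db\sigma}{\sigma^2}-\frac{\ddb\sigma}{\sigma}.
\]
The first term lies between $0$ and $C|dw|^2$. This gives \eqref{omega} and the gradient bound. By concavity $\sigma(tw)\geq c(1-t+\sigma(w))$ for $0\leq t\leq1$, which gives the length bound.

Let $0\leq a\leq a'$, with functions $\sigma$ and $\sigma'$. On $\{\sigma>0\}$ we have $\sigma\leq\sigma'$ and $|\partial\sigma'-\partial\sigma|\leq C\sigma'|dw|$. So (2) follows from \eqref{omega}. The case $a=0$ gives a metric comparable to $\omega_\B$.

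For (3), take a point $w_0$ and let $\sigma_0=\sigma(w_0)$. If $\sigma_0>\frac14$, use a translate of the coordinates $w$. Otherwise choose a uniformly bounded, uniformly nondegenerate basis $X_1,\dots,X_n$ with $X_1,\dots,X_{n-1}\in\ker\partial\sigma(w_0)$, and put
\[
w=w_0+\sqrt{\sigma_0}\sum_{j<n}t_jX_j+\sigma_0t_nX_n .
\]
For $|t|<c$ the function $\sigma/\sigma_0$ is comparable to $1$ and has bounded derivatives. Moreover $\omega\asymp|dt|^2$. If $\varrho\geq-\eps$ at $w_0$, then $\sigma_0\leq C\delta$ and $|\partial\varphi/\partial t_n|\geq c$. This proves (3) for unbranched models.

If $|u(w_0)|^2\leq\sigma_0\leq\frac14$, then $|y(w_0)|^2\geq\frac12$. So we may also arrange $du(X_1)=1$ and $du(X_j)=0$ for $j>1$. In particular, points at which $\tau:=(|u|^2/\sigma)^{1/d}$ is small are close to $\{u=0\}$. When $w_0\in\{u=0\}$, a chart on the branched model is obtained by writing $t_1=s^d$. In this chart $\tau=|s|^2(\sigma/\sigma_0)^{-1/d}$ has bounded derivatives, and
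\[
\omega\asymp|s|^{2d-2}|ds|^2+\sum_{j>1}|dt_j|^2 .
\]
Since $-\log\sigma$ is plurisubharmonic,
\[
\ddb\tau\geq\tau\sqrt{-1}\,\partial\log\tau\wedge\db\log\tau\geq c\,|ds+O(|s|)|^2 .
\]
Thus $\omega+b\,\ddb\tau$ is uniformly positive for small $\tau$ and any fixed $b>0$. Let $\theta=b\chi(\tau)\tau$, where $\chi$ is a cutoff function equal to $1$ near $0$ and with small support. Where $\chi\neq1$, the form $\omega$ is already uniformly positive. Hence $g$ is uniformly positive if $b$ is small. Translating and shrinking the charts finishes the proof.
\end{proof}

The next lemma describes a gauge near a distant hyperplane.

\begin{lemma}\label{zoom}
Let $P=e^hp$ with $p\in\mathcal P$ in a frame with origin $o'$. Let $H$ be a hyperplane at distance $\ell$ from $o'$. Choose a new frame in which $H=\{Z_n=0\}$ and $o'$ is the point $(y,u)=(0,\tanh\ell)$. Then there is a number $h'$ such that, as $\ell\to\infty$ and uniformly in $p$,
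\begin{align*}
e^{-h'}P&\to|Z_0-Z_n|^2&&\text{in $C^6$ on compact subsets of $\{Z_0\neq Z_n\}$},\\
\mathsf M\big(e^{-h'}P,\tfrac1{100}|Z|^2\big)&\to p_*&&\text{in $C^6$ on the unit sphere}.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{zoom}]
After a unitary change, which preserves $\mathcal P$, the old coordinates are
\[
(Z_0\cosh\ell-Z_n\sinh\ell,\ Z',\ Z_n\cosh\ell-Z_0\sinh\ell)
=\tfrac12e^{\ell}\big[(Z_0-Z_n)(1,0,-1)+O(e^{-\ell})Z\big].
\]
The first limit follows with $e^{h'}=\frac14e^{h+2\ell}p(1,0,-1)$. We also get $e^{-h'}P\leq C(|Z_0-Z_n|^2+e^{-2\ell}|Z|^2)$ everywhere. So on a fixed neighborhood of $\{Z_0=Z_n\}$ both sides of the second limit equal $|Z|^2/100$. Elsewhere the first limit applies.
\end{proof}

For large $\Lambda$, let $\Delta=\{|\xi|\leq\Lambda^2,\ |z|\leq2\Lambda\}$. We consider gauges which satisfy
\begin{equation}\label{flat}
P=e^h|Z_0-Z_n|^2(1+E)\ \text{ on }\Delta,\qquad\|E\|_{C^6(\Delta)}\leq\Lambda^{-10}.
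\end{equation}

\begin{lemma}\label{siegel}
Assume \eqref{flat} and $a=\eps e^h\leq3\delta$. Put $\Sigma=2\re\xi-1-|z|^2+a(1+E)$. On $\Delta\cap\{\varrho<\eps\}=\Delta\cap\{\Sigma>0\}$ we have
\[
\Sigma\asymp e^{h-\varphi},\qquad\omega\asymp\frac{|dz|^2}{\Sigma}+\frac{|\partial\Sigma|^2}{\Sigma^2},\qquad|d\log\xi|_\omega\leq C .
\]
Each point of this set is joined to the origin, inside the set, by a path of length at most $C(\log\Lambda+|\varphi-h|)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{siegel}]
Here $\varphi=h+\log(1+E)-\log\Sigma$. We have $\re\xi\geq\frac14$ and $\Sigma+|z|^2\leq C|\xi|$, and therefore $|d\xi|\leq C|\partial\Sigma|+C|\xi|^{1/2}|dz|$. So the derivatives of $E$ are negligible in $\omega$, and the three estimates follow.

Given $(z,\xi)$, put $\xi_*=\max(|\xi|,1)$. Let $\gamma(t)$, $0\leq t\leq1$, be the segment from $(0,\xi_*)$ to $(z,\xi)$. Since $\Sigma-aE$ is concave, $\Sigma(\gamma(t))\geq\frac12(1-t)\xi_*+t\Sigma(z,\xi)$. Also $|z|^2+|\partial\Sigma(\gamma')|\leq C\xi_*$. Hence $\gamma$ has length at most $C(1+|\log(\xi_*/\Sigma(z,\xi))|)$. The real segment from $(0,\xi_*)$ to the origin $(0,1)$ has length at most $C\log\Lambda$.
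\end{proof}

\section{Finite approximations of the branched cover}\label{sec3}

Our parameters are chosen in the order $\delta,L,\kappa,\Lambda,R$. All but $R$ depend only on $n$ and $d$. The numbers $L>\log4$, $\kappa$ and $\Lambda$ will be fixed in Section \ref{sec4}. Let $\HH$ be $R$-separated, and put
\[
t_k=\tfrac R2+kL,\qquad\eps_k=\delta e^{-t_k}\qquad(k\geq0).
\]

\subsection{The branching operation}
Choose $o\in\B$ at distance at least $R/2$ from every member of $\HH$. For example, take a point at distance exactly $R/2$ from one of them. Let $W_0$ be the model with origin $o$, gauge $|Z|^2$, height $0$ and thickness $\eps_0$.

We construct complex manifolds $W_k$ and $\wh W_k$, called \emph{stages}, of thickness $\eps_k$ and $\eps_k/2$ respectively. Each stage $W$ has a holomorphic map $\pi:W\to\PP^n$ and a function $P$ on $\pi^*\mathcal O(-1)$ which is locally the pullback of a gauge. So $\varrho,\varphi,\omega$ are defined by \eqref{defs}. We always set
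\[
W_{k+1}=\{\varrho<\eps_{k+1}\}\subset\wh W_k .
\]
Write $W^\circ=\{\varrho<0\}$, and give it the \emph{hyperbolic} length metric $\pi^*\omega_\B$. The components of the preimages in $W^\circ$ of members of $\HH$ are called \emph{divisors}. A divisor is \emph{pending} if $\pi$ is not branched along it. Its depth is the minimum of the depths of its points. The stages will have the following properties.

\begin{itemize}
\item \textbf{Property (A)}: If $\eps$ is the thickness of $W$, then $\varrho<\eps$, and $\{\varrho\leq\eps'\}$ is compact for every $\eps'<\eps$.
\item \textbf{Property (B)}: $W^\circ$ is connected and simply connected. The map $\pi:W^\circ\to\B$ is a finite branched cover. It is branched only along divisors, and there to order $d$.
\item \textbf{Property (C)}: Pending divisors have depth at least $t_k-L$ in $W_k$, and at least $t_k$ in $\wh W_k$.
\end{itemize}

These hold for $W_0$, where every hyperplane has depth at least $R-1$. Property (B) implies that
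\begin{equation}\label{sep}
\text{distinct divisors are at hyperbolic distance at least $R$.}
\end{equation}
Indeed, the open $R$-neighborhood of $H\in\HH$ is a disc bundle over $H$ and meets no other member of $\HH$. So each component of its preimage contains exactly one divisor.

\begin{definition}\label{boxdef}
Let $D$ be a pending divisor of $W_k$. A \emph{box} for $D$ consists of a frame with $\pi(D)=\{Z_n=0\}\cap\B$, a number $h_D\in[t_k-L-1,t_k+1]$, a gauge $P_D$, and an open set $U_D\supset D$ in $W_k$, such that:
\begin{enumerate}
\item $P_D$ satisfies \eqref{flat} with $h=h_D$, and $p_D:=\mathsf M(e^{-h_D}P_D,|Z|^2/100)$ belongs to $\mathcal P$;
\item $\pi$ maps $U_D$ biholomorphically onto $\Delta\cap\{|\xi|<\Lambda^2,\ Q+\frac12\eps_kP_D>0\}$, and it maps $\overline{U_D}$ homeomorphically onto the closure of this set;
\item $P=P_D\circ\pi$ on $U_D$.
\end{enumerate}
\end{definition}

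By (A) and \eqref{sep}, only finitely many pending divisors of $W_k$ have depth less than $t_k$. Suppose that they have pairwise disjoint boxes. This will be proved in Proposition \ref{boxes}. We now branch along each such $D$.

Let $\mathcal S=\{v\neq0,\ |\arg v|<\pi/d\}$. Consider the branched model given by the frame of $D$, the gauge $e^{h_D}p_D$ and the thickness $\eps_k/2$. The \emph{cap} $K_D$ is the part of this model where $v\notin\mathcal S$. Its \emph{height} is $h_D$, and its \emph{center} $c_D$ is the point $(y,v)=0$. Define
\[
\wh U_D=K_D\cup\{(y,v):\ v\in\mathcal S,\ (y,v^d)\in\pi(U_D)\},\qquad\pi(y,v)=(y,v^d).
\]
We use the gauge $e^{h_D}p_D$ on $K_D$ and the gauge $P_D$ on the rest.

At a point of either domain with $|\xi|<2$ we have $|w|\leq2$, so $|Z|^2\leq20|Z_0-Z_n|^2$. Hence $e^{h_D}p_D=P_D$ there. It follows that $\wh U_D$ is open in $\C^n$ and that $P$ is smooth on it. Moreover,
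\[
K_D^+=K_D\cup\{(y,v)\in\wh U_D:\ v\in\mathcal S,\ \re v^d<\tfrac12\}
\]
is an open subset of the branched model, with the gauge of that model.

We obtain $\wh W_k$ from $\{\varrho<\eps_k/2\}\subset W_k$ by replacing each $U_D$ with $\wh U_D$. The two are identified along the collar $\{2<|\xi|<\Lambda^2\}$ by the branch $v=u^{1/d}\in\mathcal S$. The same branch identifies $\wh U_D\setminus K_D$ with $U_D\setminus\{u\in(-\infty,0]\}$. The caps are closed, and
\begin{equation}\label{offcaps}
\wh W_k\setminus\bigcup_DK_D\ \text{ is an open subset of }W_k,\text{ with the same $\pi$ and $P$.}
\end{equation}

\begin{lemma}\label{persist}
If $R$ is large, then $\wh W_k$ and $W_{k+1}$ have Properties (A), (B) and (C).
\end{lemma}

\begin{proof}[Proof of Lemma \ref{persist}]
Property (A) and the covering statement in (B) are clear, since each operation adds $d-1$ sheets. The parts of $U_D$, of $\wh U_D$ and of the collar on which $\varrho<0$ retract onto their slices $\{y=0\}$. The first two slices are simply connected, and the third is connected. By van Kampen's theorem, the replacement does not change the fundamental group.

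Let $x$ lie on a pending divisor of $\wh W_k$. If $x$ is in no cap, then it lies on a pending divisor of $W_k$ along which we did not branch. So its depth is at least $t_k$. If $x\in K_D$, then $\pi(x)$ lies on a hyperplane at distance at least $R$ from $\pi(c_D)$. So its depth is at least $h_D+2R-C\geq t_k$.
\end{proof}

\subsection{Uniform geometry of the stages}
Let $W$ be a stage which has already been constructed. Every point has a neighborhood isomorphic to an open set in a model or a branched model. So $|d\varphi|\leq C$, and by (A) closed $\omega$-balls are compact.

Let $S\subset W$ be an $\omega$-ball. If $S$ misses the caps of the most recent operation, then it is a subset of the previous stage by \eqref{offcaps}. We continue backwards in this way. Either we reach $S\subset W_0$, in which case we put $h=0$, or we reach a stage $\wh W_j\supset S$ in which $S$ meets a newly attached cap $K$. We then call $K$ a \emph{last cap} of $S$ and let $h$ be its height.

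\begin{lemma}\label{local}
There is $c_0>0$ with the following property. Let $S=B(x,2r)$, and suppose that
\begin{equation}\label{small}
r\sup_Se^{(h-\varphi)/2}\leq c_0 .
\end{equation}
Then $B(x,r)$ is isomorphic, together with $\pi$ and $P$, to a ball of radius $r$ in the branched model of $K$ or in the initial model. Here the model is taken with the thickness of $W$. Condition \eqref{small} always holds in the presence of a last cap if $r\leq10r_0$, for a suitable $r_0=r_0(n,d)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
By \eqref{omega}, along a path in $S\cap K^+$ we have $|du|\leq Ce^{(h-\varphi)/2}ds$, where $ds$ is $\omega$-arclength. A path which starts in $K$ and leaves $K^+$ changes $\re u$ by at least $\frac12$. So \eqref{small} gives $S\subset K^+$ if $c_0$ is small. If there is no last cap, then $S\subset W_0$, and \eqref{small} is not needed.

In both cases $S$ embeds in the model by a local isometry. Closed balls in $W$ are compact, so every path in the model which starts at $x$ and has length less than $r$ stays in the image. This proves the first assertion. The second holds because $\varphi\geq h-C$ on $K$ and $|d\varphi|\leq C$.
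\end{proof}

We use this $r_0$ in Lemma \ref{model}. The function $\theta$ is determined by $P$ and by the unique branch divisor within distance $r_0$, if there is one. So $\theta$ is globally defined on $W$. We conclude that
\begin{equation}\label{bdd}
g=\ddb(\varphi+\theta)\ \text{ is a complete K\"ahler metric on $W$,}
\end{equation}
and that $W$ has the charts of Lemma \ref{model}(3), with constants independent of the stage and of $\HH$. In particular $\dist_g\leq C(1+\dist_\omega)$.

\begin{lemma}\label{descent}
Let $W$ have thickness $\eps$, and let $s\geq0$. Two points of $\{\varrho\leq-e^{-s}\eps\}$ at $\omega$-distance at most $r$ are at hyperbolic distance at most $C(r,s)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{descent}]
Join the points by a path of $g$-length at most $C(1+r)$. On this path $\varphi\leq\log(1/\eps)+C(1+r)$. The vector field $-\nabla\varphi/|\nabla\varphi|^2$, defined by $g$, has bounded $C^1$ norm on $\{\varrho\geq-\eps\}$. Its flow retracts $W$ onto $\{\varrho\leq-e^{-s}\eps\}$. Along our path this takes time at most $C(1+r)$, so the retraction has Lipschitz constant at most $C(r)$ there. Now apply Lemma \ref{model}(2) to the retracted path.
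\end{proof}

The retraction also shows that every stage is connected.

\subsection{Existence of boxes}
The next result completes the inductive construction.

\begin{proposition}\label{boxes}
Given a large $\Lambda$, the following holds for all sufficiently large $R$, independently of $k$. If $W_k$ has been constructed, then its pending divisors of depth less than $t_k$ have pairwise disjoint boxes.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{boxes}]
Write $t=t_k$ and $\eps=\eps_k$. We choose $r$ large in terms of $\Lambda$, then $s$ large in terms of $r$ and $\Lambda$, and then $R$ large. Let $D$ be one of the divisors, and let $x\in D$ be a point of least depth. This depth lies in $[t-L,t)$, so $|\varphi(x)-t|\leq C$. Let $S=B(x,2r)$, and let $h$ be as in Lemma \ref{local}.

\textbf{Step 1:} We claim that $h\leq t-s$. This is clear if $S\subset W_0$, because $t\geq R/2$. Otherwise let $K\subset\wh W_j$ be a last cap of $S$, so that $j<k$. Suppose that $h>t-s$. Then $t_j>t-s-1$.

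We work in $\wh W_j$, with its own thickness. On $S$ we have $\varrho<\eps_j/4$, so there the function $\varphi$ of $\wh W_j$ is at most $h+C$. By Lemma \ref{model}(1), a point of $S\cap K$ is joined to the center of $K$ by a radial path in $K$ of bounded length. By Lemma \ref{model}(2), the point $x$ is then at distance at most $C(1+r)$ from this center. Both points lie in $\{\varrho\leq-e^{-s-3}\eps_j\}$. By Lemma \ref{descent} their hyperbolic distance is at most $C(r,s)<R$. But they lie on different divisors, because $x$ is not a branch point. This contradicts \eqref{sep}.

\textbf{Step 2:} On $S$ we have $\varphi\geq t-C(1+r)$. So Step 1 gives \eqref{small} for large $s$. We may therefore identify $B(x,r)$ with a ball in a model or a branched model of height $h$. Let $o'$ be its origin and $P_D$ its gauge. Put $H=\pi(D)$ and $\ell=\dist(o',H)$, and let $x_0\in H$ be the point nearest to $o'$.

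For $x'\in H$ we have $\cosh\dist(o',x')=\cosh\ell\,\cosh\dist(x_0,x')$. Hence
\[
\log(P_D/Q)(x')=h+2\ell+2\dist(x_0,x')+O(1).
\]
A geodesic of bounded length in $H$ which starts at $\pi(x)$ lifts to $D\cap B(x,r)$. Since $x$ has least depth, it follows that $\dist(\pi(x),x_0)\leq C$. So $x_0$ has a lift in $D\cap B(x,r)$, and $2\ell\geq s-C$.

Apply Lemma \ref{zoom}. For large $s$ we obtain a frame with origin $x_0$ and a number $h_D$ for which Definition \ref{boxdef}(1) holds. On $H\cap\B$ we have $P_D/Q=e^{h_D}(1+E)/(1-|y|^2)$. Evaluating at $\pi(x)$ and at $x_0$ gives $t-L-1\leq h_D\leq t+1$.

\textbf{Step 3:} Suppose that the model is branched, along $H'\in\HH$. Then $o'\in H'$. Also $H'\neq H$, since $x$ is not a branch point. In the new frame write
\[
H'=\{e_0Z_0-e'\cdot Z'-e_nZ_n=0\},\qquad|e'|^2+|e_n|^2=|e_0|^2+1 .
\]
Then $|e_0|=\sinh\dist(x_0,H')\geq\sinh R$. The condition $o'\in H'$ gives $e_n/e_0=\coth\ell$, and hence $|e'/e_0|\leq1/\sinh R$. So the linear form defining $H'$ is, up to a factor, close to $Z_0-Z_n$. The same is true of the zeroth coordinate $Z_0\cosh\ell-Z_n\sinh\ell$ of the old frame. Their quotient, which is the old coordinate $u$, is therefore nonzero and nearly constant on $\Delta$. Thus the branched cover is trivial over $\Delta$.

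In either case we can lift $\Delta\cap\{Q+\eps P_D>0\}$ to the model, through $x$. On the compact part where $\varrho\leq\eps/2$ we have $|\varphi-h_D|\leq C\log\Lambda$. By Lemma \ref{siegel}, the lift of this part lies in $B(x,r)$ if $r\geq C\log\Lambda$. This defines $U_D$, and it gives (2) and (3) of Definition \ref{boxdef}.

\textbf{Step 4:} If the boxes of two divisors met, the corresponding points of least depth would be at $\omega$-distance at most $2r$. Both lie in $\{\varrho\leq-\eps\}$. Lemma \ref{descent} would then contradict \eqref{sep}.
\end{proof}

\section{Embeddings between consecutive stages}\label{sec4}

Fix $k$, and write $t=t_k$ and $\eps=\eps_k$. In this section $D$ runs over the divisors along which we branched to obtain $\wh W_k$. The objects $\varphi,\omega,g$ are those of $\wh W_k$.

\subsection{A local vector field}
On $\wh U_D$ we put $q=1-v$ and $\zeta=1/q$, and we normalize $Z_0=1$. Then $Q=1-|y|^2-|v|^{2d}$. We have $|1-v^d|\asymp|q|$ for $v\in\mathcal S$, and $|q|\geq\sin(\pi/d)\geq1/d$ on $K_D$. Hence
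\begin{equation}\label{Pq}
P\asymp e^{h_D}|q|^2\ \text{ on }\wh U_D,\qquad|\zeta|\leq d\ \text{ on }K_D .
\end{equation}
Since $Q+\frac12\eps P>0$, we get $|v|^2-1\leq C\delta|q|^2$. So for small $\delta$,
\begin{equation}\label{halfplane}
\re\zeta=\frac12+\frac{1-|v|^2}{2|q|^2}>0\quad\text{on }\wh U_D .
\end{equation}
For $0<\kappa<1$ define
\[
f(\zeta)=\frac{e^{-\kappa\sqrt\zeta}}{1+\kappa\zeta},\qquad
V_D=f(\zeta)\Big(q^2\frac{\partial}{\partial v}-q\sum_jy_j\frac{\partial}{\partial y_j}\Big).
\]
This is a holomorphic vector field on $\wh U_D$, and $V_D\zeta=f(\zeta)$. For $\re\zeta>0$ and $|\zeta|\geq\frac13$ we have
\begin{equation}\label{fbounds}
|f|\leq e^{-\kappa|\zeta|^{1/2}/2},\qquad|f-1|\leq3\kappa|\zeta|,\qquad\re f\geq-\sqrt\kappa .
\end{equation}
For the last inequality, note that $\re(1+\kappa\zeta)^{-1}\geq0$ and
\[
|f-(1+\kappa\zeta)^{-1}|\leq\frac{\kappa|\zeta|^{1/2}}{|1+\kappa\zeta|}\leq\sqrt\kappa .
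\]

\begin{lemma}\label{inward}
There is a constant $C_1$, independent of $L$, $\kappa$ and $\Lambda$, such that
\[
2\re(V_D\varrho)\leq C_1\varrho+C_1\sqrt\kappa\,e^{-h_D}\qquad\text{on }\wh U_D\cap\{\varrho\geq0\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{inward}]
Put $\beta=1-|v|^{2d}-d|v|^{2d-2}(1-|v|^2)$. By Taylor's formula,
\[
0\leq\beta\leq C(1-|v|^2)^2\leq C|q|^2 .
\]
Using $\overline vq^2=q(1-|v|^2)-|q|^2$ and $|y|^2=1-|v|^{2d}-Q$, we find
\[
-V_DQ=fqQ-\beta q+\beta(1-f)q-d|v|^{2d-2}|q|^2f .
\]
The first term is at most $C|Q|$ in modulus. If $|v|\leq1$, then $-\beta\re q\leq0$. If $|v|>1$, then $\beta\leq C(|v|^{2d}-1)\leq C|Q|$. By \eqref{fbounds}, the real parts of the last two terms are at most $C\sqrt\kappa|q|^2$. Thus
\[
-\re(V_DQ)\leq C|Q|+C\sqrt\kappa\,|q|^2 .
\]
Next, $|V_D\log P|\leq C$. On $K_D$ this holds because $p_D\in\mathcal P$. Elsewhere it follows from \eqref{flat}, since $V_D\log(1-v^d)=O(|q|)$ and $V_D$ has coefficients $O(\Lambda)$ in the coordinates $(z,\xi)$. Now use $V_D\varrho=-V_DQ/P-\varrho\,V_D\log P$ and \eqref{Pq}.
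\end{proof}

We now fix $L$ so that
\begin{equation}\label{Ldef}
e^{4dC_1-L}\leq\tfrac1{16}.
\end{equation}

\subsection{A global vector field}
Let $\chi_D$ be a cutoff function on $\wh U_D$ with values in $[0,1]$. It equals $1$ on $K_D$. Off $K_D$ it is a fixed function of $|\xi|/\Lambda$, equal to $1$ for $|\xi|\leq\Lambda$ and to $0$ for $|\xi|\geq2\Lambda$. Then $\chi_DV_D$ extends by zero to a smooth vector field on $\wh W_k$.

\begin{lemma}\label{dbar}
There are a constant $N=N(n,d)\geq 1$ and a smooth vector field $G$ of type $(1,0)$ on $\wh W_k$ such that $V=\sum_D\chi_DV_D-G$ is holomorphic and
\[
|G|_g\leq\gamma\,e^{N(\varphi-t)/2},\qquad\gamma=\Lambda^Ce^{-c\kappa\sqrt\Lambda}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{dbar}]
We use three standard consequences of the uniform charts.
\begin{itemize}
\item The curvature of $g$ is bounded.
\item For some $C_2=C_2(n,d)$, a $g$-ball of radius $r$ has volume at most $Ce^{C_2r}$, and it contains at most $Ce^{C_2r}$ points of any $1$-separated set.
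\item A partition of unity gives smooth functions $\psi_D$ with $|\psi_D-\dist_g(\cdot,c_D)|\leq C$ and with bounded gradient and Hessian.
\end{itemize}
The bound on $d\log\xi$ in Lemma \ref{siegel} shows that $K_D$ is far from the complement of $\wh U_D$ when $\Lambda$ is large. So the centers $c_D$ are $1$-separated. Put $A=C_2+1$. Then $\sum_De^{-A\psi_D}\leq C$.

Let $\Psi_D=N(\varphi+\theta)-2A\psi_D$. By \eqref{bdd}, for large $N$ the bundle $T^{1,0}\wh W_k\otimes K_{\wh W_k}^{-1}$, with its metric multiplied by $e^{-\Psi_D}$, has Nakano curvature at least $g\otimes\operatorname{Id}$. The form $\alpha_D=\db\chi_D\otimes V_D$ is $\db$-closed. By the $L^2$ existence theorem on complete K\"ahler manifolds \cite[Th\'eor\`eme 4.1]{Dem}, there is $G_D$ with
\[
\db G_D=\alpha_D,\qquad\int|G_D|_g^2e^{-\Psi_D}dV_g\leq\int|\alpha_D|_g^2e^{-\Psi_D}dV_g,
\]
provided that the right side is finite.

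On the support of $\alpha_D$ we have $\Lambda\leq|\xi|\leq2\Lambda$ and $|\zeta|\geq c\Lambda$. This set is far from all branch divisors, so $g=\omega$ there. Put $\mu=\varphi-t$. Lemma \ref{siegel} and \eqref{fbounds} give, on this set,
\[
\mu\geq-C\log\Lambda,\qquad\psi_D\leq C(\log\Lambda+|\mu|),\qquad|\alpha_D|_g\leq\Lambda^Ce^{C|\mu|}e^{-c\kappa\sqrt\Lambda}.
\]
Here we use that the path in Lemma \ref{siegel} meets $\{u\in(-\infty,0]\}$ only at the origin. The bound on $\psi_D$ also shows that the part of the support where $\mu\leq m$ has volume at most $\Lambda^Ce^{C|m|}$.

None of these constants depends on $N$. Fix $N$ large enough to dominate the resulting exponents of $e^{|\mu|}$, and sum over the sets $\{m-1<\mu\leq m\}$. We obtain
\[
\int|\alpha_D|_g^2e^{-\Psi_D}dV_g+\sup|\alpha_D|_g^2e^{-\Psi_D}\leq\Lambda^Ce^{-c\kappa\sqrt\Lambda}e^{-Nt}.
\]
The weight $\Psi_D$ has bounded oscillation on each chart. The interior estimate for $\db$ in these charts then gives
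\[
|G_D|_g\leq\Lambda^Ce^{-c\kappa\sqrt\Lambda}\,e^{N(\varphi-t)/2}e^{-A\psi_D}.
\]
Take $G=\sum_DG_D$.
\end{proof}

\subsection{The flow}

\begin{proposition}\label{embed}
If $\kappa$ is small and then $\Lambda$ is large, the flow of $V$ is defined on $W_{k+1}\subset\wh W_k$ up to time $4d$. Its time $4d$ map is an injective holomorphic map
\[
E_k:W_{k+1}\longrightarrow\wh W_k\setminus\bigcup_DK_D\subset W_k .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{embed}]
On $\{\varrho\leq\eps/4\}$ we have $\varphi\leq t+C$, so $|G|_g\leq C\gamma$. On $\{0\leq\varrho\leq\eps/4\}$ we also have $|d\varrho|_g\leq C\eps$. The sets $\wh U_D$ are disjoint, and $e^{-h_D}\leq C\eps$. So by Lemma \ref{inward}, along a trajectory in this region,
\[
\dot\varrho\leq C_1\varrho+C(\sqrt\kappa+\gamma)\eps .
\]
On $W_{k+1}$ we have $\varrho<e^{-L}\eps$. Take $\kappa$ small, and then $\Lambda$ so large that $\gamma$ is small. By Gronwall's inequality and \eqref{Ldef}, a trajectory which starts in $W_{k+1}$ satisfies $\varrho\leq\eps/8$ up to time $4d$. By Property (A) it exists for this time. The time $4d$ map is then holomorphic and injective.

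Suppose that such a trajectory ends in $K_D$. By \eqref{Pq}, $|\zeta|\leq d$ at its endpoint. Consider the closed subset $\{|\zeta|\leq8d,\ \varrho\leq\eps/4\}$ of $\wh U_D$. On it $\chi_D=1$. The charts centered at its points lie in $\wh U_D$, where $v$ is bounded. So $|d\zeta|_g\leq C$ on this set by the Cauchy estimates, and
\[
|\dot\zeta-1|\leq|f-1|+C\gamma\leq\tfrac12
\]
for small $\kappa$ and $\gamma$.

Follow the trajectory backwards for time $4d$. It stays in $\{|\zeta|\leq7d\}$, and $\re\zeta$ decreases by at least $2d$. So $\re\zeta\leq-d$ at the starting point, contrary to \eqref{halfplane}. Hence the image of $E_k$ misses all caps, and \eqref{offcaps} applies.
\end{proof}

\section{Uniformization of the branched cover}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $\kappa$ and $\Lambda$ as in Proposition \ref{embed}, and let $R$ be large. We use the coordinates $w$ of the initial frame, so that $W_0\Subset\{|w|<1+\eta\}$. The maps
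\[
F_k=E_0\circ\dots\circ E_{k-1}:W_k\longrightarrow W_0
\]
are holomorphic and injective.

\textbf{Step 1:} The maps $F_k$ do not degenerate. Let $B_0=\{|w|\leq1-\eta/4\}\subset W_0$. Its points have depth at most $C(\eta)$. The points of $W_k^\circ$ in a box have depth at least $t_k-C\log\Lambda$. So for large $R$ the ball $B_0$ meets no box, and it is a subset of every stage.

On $B_0$ the vector field of Lemma \ref{dbar} equals $-G$. Its Euclidean norm there is at most $C(\eta)e^{-t_k/2}$. The sum of these bounds over $k$ tends to $0$ as $R\to\infty$. Hence for large $R$ and all $k$,
\begin{equation}\label{nearid}
|F_k(w)-w|\leq\eta/8\qquad\text{for }|w|\leq1-\eta/2 .
\end{equation}

\textbf{Step 2:} The stages exhaust $Y=Y(\HH,d)$. Fix a lift of $o$ to $Y$, also denoted by $o$. By Property (B), the local degrees of $W_k^\circ\to\B$ are $1$ or $d$. So the universal orbifold cover factors through a holomorphic map $\iota_k:Y\to W_k^\circ$ with $\iota_k(o)=o$. Away from the preimages of pending divisors, $\iota_k$ is locally biholomorphic and locally isometric for the hyperbolic metrics.

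The depth function on $W_k^\circ$ is $C$-Lipschitz for the hyperbolic metric, as one sees in each model. By Property (C), the distance $r_k$ from $o$ to the pending divisors of $W_k$ tends to infinity. So $\iota_k$ is a local isometry on the ball $B_Y(o,r_k)$.

A cover of a nonpositively curved manifold branched along a totally geodesic submanifold of codimension two is locally CAT(0) \cite[\S4.4]{Gro}. Both $Y$ and $W_k^\circ$ are complete and simply connected, so they are CAT(0). Balls in a CAT(0) space are convex, and local geodesics are minimizing \cite[Chapter II.1]{BH}. Therefore $\iota_k$ is injective on $B_Y(o,r_k)$.

\textbf{Step 3:} The maps $F_k\circ\iota_k:B_Y(o,r_k)\to W_0$ are holomorphic, injective and uniformly bounded. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic map $F:Y\to\overline{W_0}$.

The ball $B_0$ meets no hyperplane, so it lifts to $Y$ through $o$. On this lift $F$ satisfies \eqref{nearid}. By degree theory, $F(Y)\supset\{|w|<1-\eta\}$. In particular, the Jacobian of $F$ is not identically zero. By Hurwitz's theorem in several variables, $F$ is injective. Thus $F$ is a biholomorphism onto a domain with the required inclusions.
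\end{proof}

\section{Compact quotients}\label{sec6}

We use two published results.

\begin{theorem}[Stover--Toledo \cite{ST}]\label{thmST}
Let $\Gamma$ be a torsion-free cocompact congruence lattice in the unitary group of a Hermitian form over a CM field, acting on $\B$, with $n\geq2$. Let $D\subset M=\Gamma\backslash\B$ be a smooth totally geodesic divisor, and let $d\geq2$. Then some finite unramified cover $M'$ of $M$ has a cyclic cover $X\to M'$ of degree $d$ which is totally branched along the preimage of $D$ and unbranched elsewhere.
\end{theorem}

\begin{theorem}[Zheng \cite{Zheng}]\label{thmZ}
A cyclic cover of a compact ball quotient, totally branched along a smooth totally geodesic divisor, has a K\"ahler metric of negative sectional curvature.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix $d\geq2$, and let $R=R(n,d,\eta)$ be as in Theorem \ref{main2}. We first recall the usual way to obtain a wide collar.

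Consider the form $\sqrt2|Z_0|^2-|Z_1|^2-\dots-|Z_n|^2$ over $\mathbb Q(\sqrt2,\sqrt{-1})$. Its Galois conjugate under $\sqrt2\mapsto-\sqrt2$ is definite. Let $\Gamma$ be the principal congruence subgroup of level $m\geq3$ in its integral special unitary group. This is a torsion-free cocompact lattice. Let $H=\{Z_n=0\}$ and $\HH=\Gamma\cdot H$.

For $\gamma\in\Gamma$, write the last diagonal entry as $\gamma_{nn}=1+mb$, with $b$ an algebraic integer. The conjugate of $\gamma_{nn}$ has modulus at most $1$, so the conjugate $b'$ of $b$ satisfies $|b'|\leq2/m$. If $b=0$, definiteness shows that $\gamma$ fixes the last basis vector, and so $\gamma H=H$. If $b\neq0$, then $|b||b'|\geq1$, and
\[
\cosh\dist(H,\gamma H)=|\gamma_{nn}|\geq\tfrac12m^2-1 .
\]
Hence $\HH$ is $R$-separated for large $m$. Its image in $M=\Gamma\backslash\B$ is a smooth compact totally geodesic divisor.

Let $X\to M'$ be given by Theorem \ref{thmST}. By Theorem \ref{thmZ}, $X$ is a compact K\"ahler manifold of negative sectional curvature. Its universal cover is a simply connected cover of $\B$ branched to order $d$ along all of $\HH$. So it is $Y(\HH,d)$, and Theorem \ref{main2} gives (i) and (ii).

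For completeness we recall why (iii) holds (compare \cite{Zheng,ST}). A totally geodesic divisor $D$ in a ball quotient of dimension $n$ has normal bundle with $c_1(N_D)=-\frac1nc_1(K_D)$ in real cohomology, where $K_D$ now denotes the canonical bundle. Suppose that $X$ is a ball quotient. A component $D$ of the ramification divisor is fixed pointwise by the deck group, so it is totally geodesic. It maps isomorphically onto a totally geodesic divisor of $M'$, and $N_{D/M'}=N_{D/X}^{\otimes d}$. Applying the formula in both manifolds gives $(d-1)c_1(K_D)=0$. This is impossible, since $K_D$ is ample and $\dim D\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\Omega$ be as in Theorem \ref{main1}. It is contractible by the Cartan--Hadamard theorem. Its Kobayashi metric is invariant under a cocompact group, so it is quasi-isometric to the negatively curved metric. Hence it is Gromov hyperbolic.

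If $\Omega$ were biholomorphic to a bounded convex domain, it would be symmetric by \cite{Fra}. Gromov hyperbolicity would force rank one, so $\Omega$ would be the ball. If it were biholomorphic to a bounded domain with $C^{1,1}$ boundary, it would be the ball by \cite{Zim}. Both cases contradict (iii).

Finally, consider the squeezing function $s_\Omega$. It is continuous and biholomorphically invariant, and it takes the value $1$ only if $\Omega$ is biholomorphic to the ball \cite{DGZ}. By cocompactness $\sup s_\Omega<1$. On the other hand, (i) gives $s_\Omega(0)\geq(1-\eta)/(1+\eta)$. Letting $\eta\to0$, we obtain infinitely many values of the invariant $\sup s_\Omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} Bridson, M. R., and Haefliger, A. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{CY} Cheng, S. Y., and Yau, S.-T. On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation. \emph{Comm. Pure Appl. Math. 33} (1980).

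\bibitem{Delin} Delin, H. Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\overline\partial$ equation. \emph{Ann. Inst. Fourier 48} (1998).

\bibitem{Dem} Demailly, J.-P. Estimations $L^2$ pour l'op\'erateur $\overline\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. \emph{Ann. Sci. \'Ecole Norm. Sup. 15} (1982).

\bibitem{DGZ} Deng, F., Guan, Q., and Zhang, L. Some properties of squeezing functions on bounded domains. \emph{Pacific J. Math. 257} (2012).

\bibitem{Der} Deraux, M. A negatively curved K\"ahler threefold not covered by the ball. \emph{Invent. Math. 160} (2005).

\bibitem{DFW} Diederich, K., Forn{\ae}ss, J. E., and Wold, E. F. Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type. \emph{J. Geom. Anal. 24} (2014).

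\bibitem{Fra} Frankel, S. Complex geometry of convex domains that cover varieties. \emph{Acta Math. 163} (1989).

\bibitem{GW77} Greene, R. E., and Wu, H. Analysis on noncompact K\"ahler manifolds. In \emph{Several complex variables}, Proc. Sympos. Pure Math. 30, Part 2. Amer. Math. Soc., 1977.

\bibitem{Gri} Griffiths, P. A. Complex-analytic properties of certain Zariski open sets on algebraic varieties. \emph{Ann. of Math. 94} (1971).

\bibitem{Gro} Gromov, M. Hyperbolic groups. In \emph{Essays in group theory}. Springer, 1987.

\bibitem{GH} Guenancia, H., and Hamenst\"adt, U. K\"ahler--Einstein metrics of negative curvature. arXiv:2503.02838.

\bibitem{Kap} Kapovich, M. Convex projective structures on Gromov--Thurston manifolds. \emph{Geom. Topol. 11} (2007).

\bibitem{MS} Mostow, G. D., and Siu, Y.-T. A compact K\"ahler surface of negative curvature not covered by the ball. \emph{Ann. of Math. 112} (1980).

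\bibitem{OA1} OpenAI. A negatively pinched K\"ahler threefold without bounded holomorphic coordinates. Preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI. One-sided negative sectional curvature and the holomorphic Liouville property. Preprint, September 2026, github.com/openai/math.

\bibitem{Rosay} Rosay, J.-P. Sur une caract\'erisation de la boule parmi les domaines de $\C^n$ par son groupe d'automorphismes. \emph{Ann. Inst. Fourier 29} (1979).

\bibitem{ST} Stover, M., and Toledo, D. Residual finiteness for central extensions of arithmetic lattices in $\mathrm{PU}(n,1)$. \emph{Michigan Math. J. 72} (2022).

\bibitem{TY} To, W.-K., and Yeung, S.-K. K\"ahler metrics of negative holomorphic bisectional curvature on Kodaira surfaces. \emph{Bull. Lond. Math. Soc. 43} (2011).

\bibitem{Wang} Wang, X. Holomorphic bisectional curvature on total spaces of holomorphic vector bundles. arXiv:2610.15271.

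\bibitem{Wong} Wong, B. Characterization of the unit ball in $\C^n$ by its automorphism group. \emph{Invent. Math. 41} (1977).

\bibitem{WuYau} Wu, D., and Yau, S.-T. Invariant metrics on negatively pinched complete K\"ahler manifolds. \emph{J. Amer. Math. Soc. 33} (2020).

\bibitem{WY} Wu, H., and Yang, B. Negatively curved K\"ahler metrics on total spaces of a class of vector bundles. arXiv preprint, 2025.

\bibitem{Zheng} Zheng, F. Examples of non-positively curved K\"ahler manifolds. \emph{Comm. Anal. Geom. 4} (1996).

\bibitem{Zim} Zimmer, A. Smoothly bounded domains covering compact manifolds. \emph{Indiana Univ. Math. J. 70} (2021).

\end{thebibliography}

\end{document}
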